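\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bh}{\hat{\beta}}
\newcommand{\sh}{\hat{\sigma}}
\newcommand{\Sh}{\hat{S}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Fdr}{\mathrm{Fdr}}
\newcommand{\fdr}{\mathrm{fdr}}
\newcommand{\FDP}{\mathrm{FDP}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Adv}{\mathrm{Adv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Conditional false discovery rates for penalized regression\\ when the feature covariance is unknown}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In high-dimensional regression, calibrated inference about which coefficients
are zero has required a known or structured feature covariance, a minimum signal
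size, or fewer than about $\sqrt n$ nonzero coefficients. We determine what can
be done without these conditions. In the Gaussian linear model with at most $k$
nonzero coefficients and an unknown, well-conditioned covariance, we construct
$z$-statistics that are standard normal under the null apart from a bias. The $k$
largest biases together have Euclidean norm $O(k\log p/\sqrt n)$, which is the
best possible bound for a single one. The statistics give calibrated local false
discovery rates and finite-sample Fdr control for $k$ nearly linear in $n$. For
$k\le p^{1/2-\nu}$ we find the boundary: $R$ signals can be discovered at the
known-covariance threshold when $R\gg k^2\log p/n$, and by no valid procedure
when $R\ll k^2\log p/n$. The optimal statistics require exhaustive search. A
semidefinite program reaches the same threshold in polynomial time when in
addition $R\gg k^4\log p/n^2$, which allows $k$ up to about $n^{2/3}$, and we
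prove a matching lower bound for low-degree polynomials.
\end{abstract}

\section{Introduction}

A feature selected by a regression model can be false in two senses. It is a
\textit{marginal} false discovery if it is unrelated to the outcome, and a
\textit{conditional} false discovery if its coefficient is zero. \citet{MB}
attach a local false discovery rate to every feature of a lasso fit, using
$z$-statistics built from partial residuals. They work in the marginal sense,
and they explain the high power of their method by this weaker guarantee. A
feature that merely accompanies a causal one is not counted as an error. The
conditional rate is the one that would tell these two features apart. We ask how
much power it really costs when there are more features than observations and
their covariance is unknown.

Two data-generating models show the difficulty. In the first, the features are
independent and $R$ of them have equal nonzero effects. In the second, those $R$
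features have no effect. Each is faintly correlated with about $k$ other
features, which have faint effects of their own. Neither the correlations nor
the faint effects can be detected, but their products add up, and the data look
the same as in the first model. With $R=1$, this is the reason that the usual
tests of a single coefficient break down once $k$ exceeds about $\sqrt n$
\citep{CaiGuo}.

Our main observation is that this distortion has a fixed budget, shared by all
the features. With suitably chosen statistics, the whole budget can be spent on
one feature, but it cannot be spent on many at once. A false discovery rate
tolerates a small fraction of errors, so it can be controlled far beyond the
$\sqrt n$ barrier. Table~\ref{Tab:summary} shows how far.

\begin{table}[htb]
\centering
\caption{\label{Tab:summary} Conditions for finding $R$ signals at the
known-covariance threshold $\sqrt{2\log(p/R)}$, while controlling the conditional
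Fdr over all $k$-sparse models with unknown covariance. The first row is the
existing guarantee. The second is necessary and sufficient in order of magnitude
(Theorem~\ref{Thm:limit}). The third is sufficient (Theorem~\ref{Thm:poly}) and
is matched by a low-degree bound (Theorem~\ref{Thm:lowdeg}).}
\medskip
\begin{tabular}{lll}
\hline
Approach & Condition & Sparsity allowed when $R\asymp k$\\
\hline
De-biasing each feature separately & $1\gg k^2\log p/n$ & $k\ll (n/\log p)^{1/2}$\\
Unrestricted computation & $R\gg k^2\log p/n$ & $k\ll n/\log p$\\
Polynomial time & $R\gg (k^2/n+k^4/n^2)\log p$ & $k\ll (n^2/\log p)^{1/3}$\\
\hline
\end{tabular}
\end{table}

Section~\ref{Sec:back} reviews earlier work and fixes the model.
Section~\ref{Sec:method} constructs the statistics and derives local and
tail-area guarantees from them. Section~\ref{Sec:power} compares their power with
that of all other valid procedures. Proofs are in the appendix.

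\section{Background}
\label{Sec:back}

\subsection{Local and tail-area false discovery rates}

The false discovery proportion (FDP) of a selected set is the fraction of its
members that are null, taken as zero for the empty set. Its expectation is the
tail-area rate Fdr \citep{BH}. The local rate fdr is the proportion of nulls
among features whose statistic lies near a given value. If nearly all features
are null and their statistics have density $f_0$, it is estimated by
$f_0(z)/\hat f(z)$, where $\hat f$ estimates the density of all the statistics
\citep{Efron}. This is one of the estimators used by \citet{MB}, and
\citet{XSF} give it a frequentist interpretation. The method depends on having
statistics whose null distribution is known.

\subsection{Penalized regression and conditional inference}

The de-biased lasso \citep{ZZ,vdG,JM14} gives such statistics for conditional
nulls. When the covariance is unknown and unstructured, each has a bias of order
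at most $k\log p/\sqrt n$, and this cannot be improved for a single coefficient
\citep{Ren,CaiGuo}. Accordingly, the Fdr guarantee of \citet{JJ} needs either $k$
below $\sqrt n$ or a sparse precision matrix. Larger $k$ is allowed when the
covariance is known \citep{JM18}. De-biasing has also been studied for groups of
coefficients \citep{MZ,vdGS}.

Sample splitting \citep{WR,BC19,Dai} gives a fully conditional guarantee when a
screening step retains every signal, which calls for a minimum signal size.
Model-X knockoffs \citep{Candes} require the distribution of the features, as do
their recent local versions when $p>n$ \citep{Soloff,Xiang}. \citet{HW} study
local rates for the lasso with independent Gaussian features. \citet{Maleki} list
Fdr control under an unknown feature distribution among the open directions of
the field. To our knowledge, the limits of this problem for $k\gg\sqrt n$ have
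not been determined before.

Several of our tools come from earlier work. Choosing de-biasing weights by
minimizing a variance under a bias constraint is due to \citet{JM14}; we
constrain many features jointly. Our semidefinite relaxation follows those for
sparse principal components \citep{dAsp,BR}. The lower bounds adapt the
hidden-signal construction of \citet{Ren} and \citet{CaiGuo}. Its computational
version resembles sparse canonical correlation analysis \citep{GMZ}, a link that
\citet{XH} use to obtain computational barriers for testing one linear
functional.

\subsection{The model}

We observe $y=X\beta+\sigma\eps$, where $X$ is $n\times p$ with independent
$N(0,\Sigma)$ rows and columns $x_j$, and $\eps\sim N(0,I_n)$ is independent of
$X$. For a fixed $\kappa\ge2$, let
\[
\Theta(k)=\bigl\{(\beta,\Sigma,\sigma):\ \|\beta\|_0\le k,\
\kappa^{-1}I\preceq\Sigma\preceq\kappa I,\ \sigma>0\bigr\}.
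\]
The analyst knows only $k$ and $\kappa$. Feature $j$ is \textit{null} if
$\beta_j=0$, that is, if it is independent of the outcome given the other
features. Write
\[
\ell=\log p,\qquad \Omega=\Sigma^{-1},\qquad \omega=\max_j\Omega_{jj}.
\]
Constants $c,C,c_0,C_1,\dots$ are positive and depend only on $\kappa$.
Throughout, $p\ge3$, $1\le k\le p/2$ and $k\ell\le c_0n$ with $c_0$ small enough.
The norm $\|\cdot\|$ is Euclidean, and
$\|\delta\|_{(k)}=\max_{|T|\le k}\|\delta_T\|$.

We start from the square-root lasso with penalty a large constant times
$\sqrt{\ell/n}$. In the setting above, its Euclidean error is at most
$C\sigma\sqrt{k\ell/n}$ with probability at least $1-C/p$
(\citealp{BCW,SZ}, with the restricted eigenvalue bound of \citealp{RWY}). Let
$\bh$ keep its $k$ largest entries. This at most doubles the error, so with the
same probability
\begin{equation}\label{eq:pilot}
h=\beta-\bh\quad\text{satisfies}\quad \|h\|_0\le 2k,\qquad
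\|h\|\le C\sigma\sqrt{k\ell/n}.
\end{equation}
Set $\sh=\|y-X\bh\|/\sqrt n$.

\section{Estimating the conditional fdr}
\label{Sec:method}

\subsection{The statistics}

For a matrix $W$ with columns $w_j\in\R^n$, define
\begin{equation}\label{eq:z}
z_j=\frac{n\bh_j+w_j^T(y-X\bh)}{\sh\|w_j\|}.
\end{equation}
With standardized features and $W=X$, this has the form of the partial residual
statistic of \citet{MB}. We instead let $W$ minimize $\max_j\|w_j\|$ subject to
\begin{equation}\label{eq:W}
\max_{|T|\le k,\,|S|\le 2k}\bigl\|(W^TX/n-I)_{T,S}\bigr\|_\op\le C_1\sqrt{k\ell/n},
\qquad
\max_{|S|\le n/\ell}\|W_S\|_\op\le C_1\sqrt n .
\end{equation}
Ties are broken by the Frobenius norm. If \eqref{eq:W} cannot be met, every $w_j$
is set to a fixed unit vector. The program is convex and involves only $X$, but
it has exponentially many constraints.

\begin{theorem}\label{Thm:z}
For every model in $\Theta(k)$,
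\[
z_j=\mu_j+\xi_j+\delta_j,\qquad
\mu_j=\frac{n\beta_j}{\sh\|w_j\|},\qquad \xi_j=\frac{w_j^T\eps}{\|w_j\|},
\]
where each $\xi_j$ is $N(0,1)$ given $X$. With probability at least $1-C/p$,
\begin{equation}\label{eq:budget}
\|\delta\|_{(k)}\le B:=\frac{C_2k\ell}{\sqrt n}
\qquad\text{and}\qquad
|\mu_j|\ge(1-\gamma)\frac{\sqrt n\,|\beta_j|}{\sigma\sqrt\omega}\ \text{ for all }j,
\end{equation}
where $\gamma=C(\sqrt{\ell/n}+k\ell/n)\le1/2$.
\end{theorem}

Separate de-biasing bounds each $|\delta_j|$ by a multiple of $B$.
Theorem~\ref{Thm:z} gives the same bound for the $k$ largest biases together. In
particular, if $B^2/s^2\le k$, then
\begin{equation}\label{eq:count}
\#\{j:|\delta_j|>s\}<B^2/s^2,
\end{equation}
since otherwise $\lceil B^2/s^2\rceil\le k$ entries would have squares summing to
more than $B^2$. We do not learn which features are badly biased, but we know
that there are few of them.

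\subsection{Calibration}

For a bin $I\subset\R$, let $N(I)$ count the features with $z_j\in I$, and let
$V(I)$ count the null ones among them. Write $\Phi(I)$ for the standard normal
probability of $I$. With a histogram for $\hat f$, the estimator $f_0/\hat f$
becomes
\[
\widehat\fdr(I)=\min\bigl\{1,\ p\,\Phi(I)/N(I)\bigr\}.
\]

\begin{theorem}\label{Thm:cal}
Let $p\to\infty$ with $k/p\to0$ and $k\ell^3/n\to0$, and let
$K\gg\ell^2+k^2\ell^3/n$. For any sequence of models in $\Theta(k)$ and any
sequence of bins $I=[z,z+\ell^{-1/2}]$ with $|z|\le2\sqrt\ell$,
\[
\Bigl|\frac{V(I)}{N(I)}-\widehat\fdr(I)\Bigr|\,\mathbf 1\{N(I)\ge K\}\to0
\quad\text{in probability.}
\]
\end{theorem}

Thus the usual estimate, with the theoretical null, matches the realized
proportion of \textit{conditional} false discoveries in any well-populated bin.
Since $k^2\ell^3/n=o(k)$, a bin holding a small fraction of $k$ features is
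enough when $k\gg\ell^2$.

\subsection{Selection with a finite-sample guarantee}

Suppose there are $m$ statistics, where for now $m=p$. For $q\in(0,1)$, put
$H=\sum_{r\le m}1/r$ and
\begin{equation}\label{eq:crit}
c_r=\Phi^{-1}\Bigl(1-\frac{qr}{4mH}\Bigr)+B\sqrt{\frac{2}{q\min(r,k)}},
\qquad r=1,\dots,m.
\end{equation}
Find the largest $r$ for which at least $r$ features have $|z_j|\ge c_r$, and
select those features. If there is no such $r$, select nothing. The first term is
the critical value of \citet{BY} at level $q/2$. We keep its harmonic factor
because Gaussian dependence can invalidate the uncorrected rule
\citep{Dobriban,Lei}. The second term divides the bias budget among the
selections.

\begin{theorem}\label{Thm:fdr}
This procedure has $\Fdr\le q+C/p$ for every model in $\Theta(k)$. Let $A$ be any
set of $R\le k$ features with $|\beta_j|\ge\sigma\mu/\sqrt n$, and let
$\alpha\in(0,1/4]$. If
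\begin{equation}\label{eq:power}
\mu\ge\sqrt{2\omega\log\frac{8mH}{qR}}
+C\Bigl\{\sqrt{\log(1/\alpha)}+\frac{B}{\sqrt{R\min(q,\alpha)}}\Bigr\},
\end{equation}
then at least $(1-2\alpha)R$ members of $A$ are selected, with probability at
least $1-\alpha-C/p$.
\end{theorem}

Nothing is assumed about the sizes of the coefficients outside $A$. The leading
term of \eqref{eq:power} is what de-biasing with the true $\Omega$ requires of
features with $\Omega_{jj}=\omega$.

\subsection{Checking a list in polynomial time}

Suppose now that a list $T$ of $m\le k$ features has been chosen on separate
data, for example by their marginal fdr. Only the columns $w_j$, $j\in T$, are
needed. Let $\Delta=W^TX/n-I_{T,\cdot}$, an $m\times p$ matrix. We minimize
$\max_j\|w_j\|$ over $W$ and a symmetric $p\times p$ matrix $U$, subject to
\begin{equation}\label{eq:sdp}
\Delta^T\Delta\preceq\frac{C_3(m+\ell)}{n}\,I+U,\qquad
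\max_{a,b}|U_{ab}|\le\frac{C_3(\ell+\sqrt{m\ell})}{n},
\end{equation}
with the same default as before if this is infeasible. By the Schur complement
formula, \eqref{eq:sdp} is a semidefinite program of polynomial size.

\begin{theorem}\label{Thm:sdp}
With this choice of $W$, Theorems~\ref{Thm:z} and~\ref{Thm:fdr} hold for the $m$
features in $T$, with $B$ replaced by
\[
B_m=\frac{C_4k\ell}{\sqrt n}\Bigl(1+\sqrt{m/\ell}\Bigr)^{1/2}.
\]
\end{theorem}

The squared budget $B_m^2$ grows like $\sqrt m$. Separate de-biasing would make
it grow like $m$, while exhaustive search keeps it constant.

\section{Power compared with other approaches}
\label{Sec:power}

In this section $\nu\in(0,1/2)$ and $q\in(0,1/3)$ are fixed, and $p\to\infty$ with
\[
k\le p^{1/2-\nu},\qquad k\ell=o(n),\qquad R\le k/2,\qquad R\to\infty .
\]
A procedure is \textit{valid} if its Fdr is at most $q+o(1)$ uniformly over
$\Theta(k)$. Let $\Theta_0(R,\mu)$ consist of the models with $\Sigma=I$ and
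exactly $R$ nonzero coefficients, each at least $\sigma\mu/\sqrt n$ in absolute
value. A procedure is \textit{powerful} if the fraction of the $R$ signals that it
selects tends to one in probability, uniformly over $\Theta_0(R,\mu)$ unless
another model is specified. Put $\mu_*=\sqrt{2\log(p/R)}$.

\subsection{The cost of not knowing the covariance}

\begin{theorem}\label{Thm:limit}
Let $t\to\infty$, arbitrarily slowly.
\begin{enumerate}
\item[(a)] If $\mu\ge\mu_*+t\,(1+k\ell/\sqrt{nR})$, the procedure of
Theorem~\ref{Thm:fdr} is valid and powerful.
\item[(b)] If $0<\mu\le\mu_*-t$, no procedure is valid and powerful, even if it
knows $\Sigma$.
\item[(c)] If $0<\mu\le\nu k\ell/(8\sqrt{nR})$, there is a model in
$\Theta_0(R,\mu)$ under which every valid procedure selects nothing with
probability at least $1-2q-o(1)$.
\end{enumerate}
\end{theorem}

Part (b) is the familiar threshold for sparse selection \citep{NT,ACR}, and we
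include a short proof. The three parts show that the smallest discoverable signal
has order
\[
\sqrt{2\log(p/R)}+\frac{k\log p}{\sqrt{nR}}.
\]
If $R\gg k^2\ell/n$, the threshold is $(1+o(1))\mu_*$, so ignorance of $\Sigma$
costs nothing to first order. If $R\ll k^2\ell/n$, no constant multiple of $\mu_*$
suffices. Part (c) applies to knockoffs with an estimated covariance, to sample
splitting and to every other method. Any of them that reliably finds such signals
must exceed its nominal Fdr somewhere in $\Theta(k)$.

\subsection{The cost of computation}

\begin{theorem}\label{Thm:poly}
Fix $\epsilon\in(0,1]$. If $\mu\ge(1+\epsilon)\mu_*$ and
$R\gg k^2\ell/n+k^4\ell/n^2$, there is a polynomial-time procedure, taking $R$ as
an input, that is valid and powerful.
\end{theorem}

The procedure ranks the features by their partial residual statistics and checks
the top $R$ with \eqref{eq:sdp} on a small held-out sample.

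To assess whether its condition can be weakened, we use the low-degree method
\citep{Hopkins,KWB}. For two laws $P,Q$ of the data, define
\[
\Adv_D(P,Q)=\sup_f\frac{\E_Qf-\E_Pf}{\sqrt{\Var_Pf}},
\]
where $f$ ranges over nonconstant polynomials in $(X,y)$ of degree at most $D$. A
vanishing advantage with $D\gg\ell$ is commonly taken as evidence that no
polynomial-time test can distinguish $P$ from $Q$. It is not a proof of this.

\begin{theorem}\label{Thm:lowdeg}
Let $D=D_p\ge1$ and $\mu>0$. In each case below, $P$ is a model in $\Theta(k)$, $Q$
is a mixture of such models, and $\Adv_D(P,Q)\to0$.
\begin{enumerate}
\item[(a)] If
$\mu^2\le\frac{\nu^2}{128}\min\{k^2\ell^2/(n\sqrt{RD}),\,k\ell/R\}$, one can take
$P\in\Theta_0(R,\mu)$ so that the following holds. The output of any valid
procedure that is powerful under $P$ gives, in linear time, a test whose
rejection probabilities under $P$ and $Q$ differ by at least $1-3q-o(1)$.
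\item[(b)] If
$\mu^2\le\frac{\nu^2}{128}\min\{k^2\ell^2/(nD),\,k\ell/R\}$, one can take $Q$
supported on models having $R$ coefficients of size at least $\sigma\mu/\sqrt n$
so that the same holds for any valid procedure that is powerful under $Q$.
\end{enumerate}
\end{theorem}

For $D\asymp\ell$ and $R\ge\ell$, the first term in (a) has the same order as
$B_R^2/R$, including the logarithms. The second has the order reached by simply
thresholding $\bh$, using \eqref{eq:pilot}. For $D$ slightly larger than $\ell$,
part (a) covers signals of size comparable to $\mu_*$ as soon as $R\ll k$ and $R$
is slightly smaller than $k^4\ell/n^2$. This matches Theorem~\ref{Thm:poly}.

Part (b) concerns signals that are masked by correlated features, and which must
be located as well as checked. Theorem~\ref{Thm:fdr} has power against these too.
Part (b) indicates that this uniform guarantee cannot be had in polynomial time
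once $k$ is well above $\sqrt n$ and $R\ll k$.

\section{Discussion}

Whether conditional false discovery rates are affordable depends on how many
discoveries there are to make. With fewer than about $k^2\log p/n$ signals near
the usual detection threshold, they are not, and the marginal approach of
\citet{MB} is a sensible retreat. With more, the conditional guarantee can be had
at no first-order loss of power. The sparsity limit $\sqrt n$ that governs a
single test moves to about $n^{2/3}$ for our polynomial-time procedure and to
$n/\log p$ with unrestricted computation.

The results have limits. The analyst must supply $\kappa$ and $k$, and
Theorem~\ref{Thm:limit}(c) shows that the cost of a generous $k$ is unavoidable.
The lower bounds assume $k\le p^{1/2-\nu}$, as in \citet{CaiGuo}, although the
results of Section~\ref{Sec:method} do not. The leading constant is shown to be
sharp only at $\Sigma=I$. The other constants have not been optimized and we
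report no simulations, so a practical implementation needs further work. We have
not treated logistic or Cox regression.

\section{Appendix}

We use two standard facts \citep{Vershynin}. The first is Bernstein's inequality:
if $Y_i$ are independent and centered with sub-exponential norms at most $L$, then
$|\sum_{i\le N}Y_i|\le CL(\sqrt{Ns}+s)$ with probability at least $1-2e^{-s}$. The
second is that an $n\times d$ standard Gaussian matrix has operator norm at most
$\sqrt n+\sqrt d+s$ with probability at least $1-2e^{-s^2/2}$.

\subsection{Proof of Theorem~\ref{Thm:z}}

\begin{lemma}\label{Lem:events}
Let $\Delta_0=\Omega X^TX/n-I$, and fix a set $T_0$ of size $m\le k$. With
probability at least $1-C/p$, \eqref{eq:pilot} holds and
\begin{enumerate}
\item[(i)] $\|(\Delta_0)_{T,S}\|_\op\le C\sqrt{k\ell/n}$ for all $|T|\le k$ and
$|S|\le2k$, and $\|(\Delta_0)_{T_0,T_0}\|_\op\le C\sqrt{(m+\ell)/n}$;
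\item[(ii)] $\|X_S\|_\op$ and $\|(X\Omega)_S\|_\op$ are at most $C\sqrt n$ for all
$|S|\le n/\ell$;
\item[(iii)] $\|(X\Omega)_j\|^2\le n\Omega_{jj}(1+C\sqrt{\ell/n})$ for all $j$;
\item[(iv)] $|\sh/\sigma-1|\le C(\sqrt{\ell/n}+k\ell/n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For unit vectors $a,b$, the quantity $a^T\Delta_0b$ is an average of $n$
independent centered variables with sub-exponential norm at most $C$. The
operator norm of a block is at most twice the maximum of $a^T\Delta_0b$ over
$1/4$-nets of the two unit spheres. There are at most $(9p)^{3k}$ pairs $(a,b)$
over all blocks $(T,S)$, and at most $9^{2m}$ for the block $(T_0,T_0)$.
Bernstein's inequality and a union bound give (i), and (iii) follows in the same
way. For (ii), it suffices to consider sets of the largest allowed size. There are
at most $p^{n/\ell}=e^n$ of these, and we apply the Gaussian matrix bound with
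$s=2\sqrt n$. Here $e^{-n}\le1/p$.

For (iv), expand
\[
\sh^2=\sigma^2\|\eps\|^2/n+2\sigma\eps^TXh/n+\|Xh\|^2/n .
\]
Outside an event of probability $C/p$, we have
$|\|\eps\|^2/n-1|\le C\sqrt{\ell/n}$ and $\|X^T\eps\|_\infty\le C\sqrt{n\ell}$. By
\eqref{eq:pilot}, the bound $\|h\|_1\le\sqrt{2k}\|h\|$ and (ii), the last two
terms are at most $C\sigma^2k\ell/n$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:z}]
Put $\Delta=W^TX/n-I$. Since $y-X\bh=Xh+\sigma\eps$, the numerator of
\eqref{eq:z} equals $n\beta_j+\sigma w_j^T\eps+n(\Delta h)_j$. This gives the
decomposition, with
\begin{equation}\label{eq:delta}
\delta_j=\Bigl(\frac\sigma\sh-1\Bigr)\xi_j+\frac{n(\Delta h)_j}{\sh\|w_j\|}.
\end{equation}
As $W$ is a function of $X$, each $\xi_j$ is $N(0,1)$ given $X$. Hence
$\max_j|\xi_j|\le2\sqrt\ell$ with probability at least $1-2/p$. We work on this
event and that of Lemma~\ref{Lem:events}.

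For $C_1$ large, (i) and (ii) show that $X\Omega$ satisfies \eqref{eq:W}. By
optimality and (iii), $\|w_j\|^2\le n\omega(1+C\sqrt{\ell/n})$ for all $j$.
Together with (iv), this is the bound on $\mu_j$.

For $c_0$ small, \eqref{eq:W} gives $|\Delta_{jj}|\le1/2$, so $w_j^Tx_j\ge n/2$.
By (ii), $\|w_j\|\ge c\sqrt n$. Because $h$ is $2k$-sparse, \eqref{eq:W} and
\eqref{eq:pilot} give $\|\Delta h\|_{(k)}\le C\sigma k\ell/n$. The second term of
\eqref{eq:delta} therefore has $\|\cdot\|_{(k)}$ norm at most $Ck\ell/\sqrt n$.
The first has norm at most $C\gamma\sqrt{k\ell}$, and
\begin{equation}\label{eq:gamma}
\gamma\sqrt{k\ell}
=C\Bigl(\frac{\sqrt k\,\ell}{\sqrt n}+\frac{k\ell}{\sqrt n}\sqrt{\frac{k\ell}{n}}\Bigr)
\le\frac{Ck\ell}{\sqrt n}.\qedhere
\end{equation}
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:cal}}

\begin{proof}
Let $\alpha\to0$ so slowly that $k\ell^3/(n\alpha^2)\to0$ and
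$(\ell^2+k^2\ell^3/n)/\alpha^2=o(K)$. Put $s=\alpha\ell^{-1/2}$, and let $I^+$ and
$I^-$ be $I$ widened and narrowed by $s$ at each end. Let $V^\pm$ count the null
features with $\xi_j\in I^\pm$. We have $B^2/s^2=o(k)$ and $B^2/s^2=o(K)$, so
\eqref{eq:count} gives
\begin{equation}\label{eq:sandwich}
V^--o(K)\le V(I)\le V^++o(K)
\end{equation}
with probability tending to one.

Condition on an $X$ for which \eqref{eq:W} holds and $\|w_j\|\ge c\sqrt n$ for all
$j$. This event has probability tending to one. Let $M=p\,\Phi(I)$. The normal
density varies by at most a constant factor over $I^+$, and at least $p-k$
features are null, so $\E V^\pm=(1+o(1))M$.

Let $\rho_{jj'}$ be the correlation of $\xi_j$ and $\xi_{j'}$. The second
constraint in \eqref{eq:W} gives $\sum_{j'\in S}\rho_{jj'}^2\le C$ for every $j$
and every $|S|\le n/\ell$. Since $\ell^2/\alpha^2=o(n/\ell)$, each $j$ has at most
$C\ell^2/\alpha^2=o(K)$ partners with $|\rho_{jj'}|>\alpha/\ell$. For every other
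pair, the ratio of the joint density to the product density on $I^+\times I^+$ is
\[
(1-\rho^2)^{-1/2}\exp\Bigl\{\frac{2\rho ab-\rho^2(a^2+b^2)}{2(1-\rho^2)}\Bigr\}
=1+O(\alpha),
\]
because $|a|,|b|\le4\sqrt\ell$. Hence $\Var\,V^\pm\le C\alpha M^2+o(K)M$.
Chebyshev's inequality and \eqref{eq:sandwich} give $|V(I)-M|=o_P(M+K)$.

Since $V(I)\le N(I)$, the event $\{N(I)\ge K,\ M>2N(I)\}$ has vanishing
probability. On $\{N(I)\ge K,\ M\le2N(I)\}$ we obtain $|V(I)-M|/N(I)=o_P(1)$.
Truncating $M/N(I)$ at one can only reduce the difference.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:fdr}}

\begin{proof}
The $c_r$ decrease in $r$. So if $r$ is the largest qualifying index, exactly $r$
features are selected. Suppose that \eqref{eq:budget} holds and $r\ge1$. By
\eqref{eq:count}, fewer than $qr/2$ features have $|\delta_j|$ larger than the
second term of $c_r$. Every other selected null feature satisfies
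\[
P_j:=2\{1-\Phi(|\xi_j|)\}\le\frac{qr}{2mH},
\qquad\text{that is,}\qquad r_j:=\lceil2mHP_j/q\rceil\le r .
\]
It follows that
\[
\FDP\le\frac q2+\sum_{j=1}^m\frac{\mathbf 1\{r_j\le m\}}{r_j}.
\]
Each $P_j$ is uniform, so $\Pr(r_j=i)\le q/(2mH)$ for every $i$, and the sum has
expectation at most $q/2$. The failure of \eqref{eq:budget} adds at most $C/p$.

For the power, let $t_\alpha=\sqrt{2\log(2/\alpha^2)}$, so that
$\Pr(|\xi_j|>t_\alpha)\le\alpha^2$. By Markov's inequality, with probability at
least $1-\alpha$ at most $\alpha R$ members of $A$ have $|\xi_j|>t_\alpha$. By
\eqref{eq:budget}, at most $\alpha R$ have $|\delta_j|>B/\sqrt{\alpha R}$. All the
remaining members satisfy
\[
|z_j|\ge(1-\gamma)\mu/\sqrt\omega-t_\alpha-B/\sqrt{\alpha R}.
\]
On the other hand,
\[
c_{\lceil R/2\rceil}\le\sqrt{2\log\{8mH/(qR)\}}+2B/\sqrt{qR}.
\]
By \eqref{eq:gamma}, $\gamma$ times the first of these terms is at most
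$CB/\sqrt{qR}$. Condition \eqref{eq:power} therefore gives
$|z_j|\ge c_{\lceil R/2\rceil}$ for at least $(1-2\alpha)R\ge R/2$ members of $A$.
The index $\lceil R/2\rceil$ qualifies, so all of them are selected.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:sdp}}

\begin{proof}
We first show that $W_0=(X\Omega)_T$ is feasible with probability at least
$1-C/p$. Split its matrix $\Delta$ into the columns in $T$ and the columns in
$T^c$, and call the blocks $\Delta_1$ and $\Delta_2$. Then
\[
\Delta^T\Delta\preceq2\,\mathrm{diag}(\Delta_1^T\Delta_1,\ \Delta_2^T\Delta_2),
\]
and $\|\Delta_1\|_\op^2\le C(m+\ell)/n$ by Lemma~\ref{Lem:events}(i).

Since $(\Omega\Sigma)_{T,T^c}=0$, the Gaussian matrices $W_0$ and $X_{T^c}$ are
independent. Condition on $W_0$ and write $W_0W_0^T=\sum_{i\le m}\lambda_ie_ie_i^T$
with orthonormal $e_i$. By Lemma~\ref{Lem:events}(ii), $\lambda_i\le Cn$. Then
\[
\Delta_2^T\Delta_2=n^{-2}\sum_{i\le m}\lambda_ig_ig_i^T,\qquad g_i=X_{T^c}^Te_i,
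\]
where the $g_i$ are independent $N(0,\Sigma_{T^c,T^c})$ vectors. The mean of this
matrix is at most $(Cm/n)I$. By Bernstein's inequality with $s=3\ell$, all its
entries lie within $C(\sqrt{m\ell}+\ell)/n$ of their means, with probability at
least $1-2/p$. Take $U$ to be twice this deviation matrix, padded with zeros.
Then \eqref{eq:sdp} holds for $C_3$ large.

As in Theorem~\ref{Thm:z}, feasibility of $W_0$ gives
$\|w_j\|^2\le n\omega(1+C\sqrt{\ell/n})$ for the optimizer. The diagonal of
\eqref{eq:sdp} gives $\Delta_{jj}^2\le C(m+\ell)/n\le1/4$ for $j\in T$, and so
$\|w_j\|\ge c\sqrt n$. Finally, using $\|h\|_1^2\le2k\|h\|^2$ and $m\le k$,
\[
\|\Delta h\|^2\le\frac{C_3}{n}\bigl\{(m+\ell)\|h\|^2+(\ell+\sqrt{m\ell})\|h\|_1^2\bigr\}
\le\frac{C\sigma^2k^2\ell^2}{n^2}\Bigl(1+\sqrt{m/\ell}\Bigr).
\]
Substituting in \eqref{eq:delta} and using \eqref{eq:gamma} gives
$\|\delta_T\|\le B_m$. The proof of Theorem~\ref{Thm:fdr} used only the
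conclusions of Theorem~\ref{Thm:z} and \eqref{eq:gamma}, so it applies unchanged.
\end{proof}

\subsection{A construction for the lower bounds}

Let $F_1$ be the first $\lfloor p/2\rfloor$ features and $F_2$ the rest. Fix
$\beta^0$ supported in $F_1$, and let $P$ be the model $(\beta^0,I,1)$. For one
observation $(x,y)$, set
\[
e=y-x^T\beta^0,\qquad g_1=(x_{F_1},e),\qquad g_2=x_{F_2}.
\]
This is an invertible linear change of variables, and $(g_1,g_2)$ is standard
normal under $P$. Put
\[
k_1=\lceil k/2\rceil,\qquad \eta^2=\frac{\nu k_1\ell}{4n}\le\frac14,
\]
and let $\theta\in[0,1/2]$. For unit vectors $u\in\R^{F_1}$ and $v\in\R^{F_2}$, let
$a=(\theta u,\eta)$. Define $Q_{u,v}$ by keeping $g_1$ and $g_2$ standard normal
and making them jointly Gaussian with $\E g_1g_2^T=av^T$. This is possible because
$\|a\|^2\le1/2$.

Under $Q_{u,v}$ the feature covariance $\Sigma$ has eigenvalues $1$ and
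$1\pm\theta$. We also have $\E xe=(0,\eta v)$ and
$\Sigma(-\theta u,v)=(0,(1-\theta^2)v)$. Hence $Q_{u,v}$ is a Gaussian linear model
with
\begin{equation}\label{eq:hidden}
\beta_{F_1}=\beta^0_{F_1}-\frac{\theta\eta}{1-\theta^2}\,u,\qquad
\beta_{F_2}=\frac{\eta}{1-\theta^2}\,v,\qquad
\sigma^2=1-\frac{\eta^2}{1-\theta^2}\in(0,1].
\end{equation}
Let $v$ equal $k_1^{-1/2}$ on a uniformly random $k_1$-subset of $F_2$ and zero
elsewhere. Let $u$ be drawn independently from a law to be specified, and let $Q$
be the resulting mixture for $n$ observations. Primes denote independent copies.

\begin{lemma}\label{Lem:adv}
Let $1\le D\le\infty$, and suppose that
$\theta^2(\E|\ip{u}{u'}|^d)^{1/d}\le\eta^2$ for all integers $1\le d\le D$. Then
$\Adv_D(P,Q)^2\le\exp(2p^{-\nu})-1$. For $D=\infty$, the same bound holds for the
$\chi^2$ divergence of $Q$ from $P$.
\end{lemma}

\begin{proof}
Let $H_d$ be the orthonormal Hermite polynomials. By Mehler's formula, the
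likelihood ratio of $Q_{u,v}$ to $P$ for one observation is
\[
\sum_{d\ge0}\|a\|^d\,H_d(\ip{a}{g_1}/\|a\|)\,H_d(\ip{v}{g_2}).
\]
The $d$th term lies in the Hermite space of degree $2d$. Its inner product in
$L^2(P)$ with the corresponding term for $(u',v')$ is $(\ip{a}{a'}\ip{v}{v'})^d$.
Multiply over the $n$ observations and average over the mixture. Since
$1+\Adv_D^2$ is the squared norm of the projection of $dQ/dP$ onto polynomials of
degree at most $D$,
\[
1+\Adv_D^2=\sum_{2d\le D}\binom{n+d-1}{d}\,\E\ip{a}{a'}^d\;\E\ip{v}{v'}^d .
\]
For $D=\infty$ this sum is one plus the $\chi^2$ divergence.

Now $\ip{a}{a'}=\theta^2\ip{u}{u'}+\eta^2$, so Minkowski's inequality gives
$|\E\ip{a}{a'}^d|\le(2\eta^2)^d$. Also $\ip{v}{v'}=J/k_1$, where $J$ is the overlap
of the two supports. The sum is therefore at most
\[
\E(1-2\eta^2J/k_1)^{-n}\le\E\exp(4n\eta^2J/k_1)=\E\,p^{\nu J}.
\]
The moment generating function of a hypergeometric variable is at most that of
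the corresponding binomial \citep[Theorem~4]{Hoeffding}. Thus
$\E\,p^{\nu J}\le\exp(k_1^2p^\nu/|F_2|)\le\exp(2p^{-\nu})$.
\end{proof}

In each application below, $\theta$ solves
\begin{equation}\label{eq:theta}
\frac{\theta\eta}{(1-\theta^2)\sqrt R}=\frac{\mu}{\sqrt n}.
\end{equation}
By continuity, there is a solution in $[0,\bar\theta]$ whenever
$\mu^2\le n\bar\theta^2\eta^2/R$. Recall that $\eta^2\ge\nu k\ell/(8n)$. In each
case \eqref{eq:hidden} has at most $R+k_1\le k$ nonzero coefficients, so every
component of $Q$ lies in $\Theta(k)$. We write $\Sh$ for the selected set.

\subsection{Proof of Theorem~\ref{Thm:limit}}

\begin{proof}
(a) Apply Theorem~\ref{Thm:fdr} with $\omega=1$ and $\alpha\to0$ slowly. Since
$R\le\sqrt p$ and $H\le1+\ell$, we have $\sqrt{2\log\{8pH/(qR)\}}=\mu_*+o(1)$.

(b) Take $\Sigma=I$, $\sigma=1$ and $b=\mu/\sqrt n$. Form $R$ disjoint blocks of
$m=\lfloor p/R\rfloor$ features, and give the coefficient $b$ to one uniformly
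chosen feature in each block. Fix a block, with signal $j$, and condition on the
other signals. Subtracting them leaves $\tilde y=bx_j+\eps$.

Compare this law with a reference law under which $\tilde y\sim N(0,(1+b^2)I)$ is
independent of $(X,j)$. The log likelihood ratio is
\[
\Lambda=\frac n2\log(1+b^2)+\frac{\|\tilde y\|^2}{2(1+b^2)}-\frac{\|\eps\|^2}{2}.
\]
Under the true law it has mean at most $\mu^2/2$ and variance
$nb^2/(1+b^2)\le\mu^2$. Let $G$ be the event that $j\in\Sh$ and that $\Sh$ has at
most $t$ members in this block. Under the reference law $G$ has probability at
most $t/m$. With $\lambda=\log m-2\log t$, its true probability therefore satisfies
\[
\Pr(G)\le\Pr(\Lambda>\lambda)+e^\lambda t/m\le C/t^2+1/t .
\]
The last step is Chebyshev's inequality: $\mu\le\sqrt{2\log m}-t/2$ for large $p$,
and so $\lambda-\mu^2/2\ge ct\sqrt{\log m}$.

If $|\Sh|\le2R$, at most $2R/t$ blocks contain more than $t$ selections. The
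expected number of true selections on $\{|\Sh|\le2R\}$ is therefore $o(R)$. If
$|\Sh|>2R$ then $\FDP>1/2$, which for a valid procedure has probability at most
$2q+o(1)$. Since $2q<1$, the procedure is not powerful.

(c) Let $T=\{1,\dots,R\}$, $\beta^0=(\mu/\sqrt n)\mathbf 1_T$ and
$u=\mathbf 1_T/\sqrt R$. The assumption on $\mu$ lets us solve \eqref{eq:theta}
with $\theta\le\eta$. Lemma~\ref{Lem:adv} with $D=\infty$ shows that $P$ and $Q$
are at total variation distance $o(1)$. By \eqref{eq:hidden}, every feature in $T$
is null under $Q$, while every feature outside $T$ is null under $P$. Reading
$0/0$ as $0$, validity gives
\[
P(\Sh\ne\emptyset)=\E_P\frac{|\Sh\cap T|}{|\Sh|}+\E_P\frac{|\Sh\setminus T|}{|\Sh|}
\le\E_Q\FDP+o(1)+\E_P\FDP\le2q+o(1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:poly}}

\begin{proof}
Split the observations into three parts, of sizes
$n_1=n_3=\lfloor\epsilon n/8\rfloor$ and $n_2=n-2n_1$. Compute $\bh$ on the first
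part. On the second, compute
\[
s_j=\bh_j+x_j^T(y-X\bh)/n_2,
\]
and let $T$ contain the $R$ features with the largest $|s_j|$. On the third, apply
the procedure of Theorem~\ref{Thm:sdp} to $T$. Since $T$ is independent of the
third part, the whole procedure is valid. It runs in polynomial time, as the
convex programs need to be solved only to polynomial accuracy: the resulting
errors are absorbed by the constants.

Now take a model in $\Theta_0(R,\mu)$, and condition on a first part for which
\eqref{eq:pilot} holds, so that $\|h\|=o(\sigma)$. Then $s_j-\beta_j$ is an average
of $n_2$ independent centered variables, with variance
$\sigma^2+\|h\|^2+h_j^2=(1+o(1))\sigma^2$ and sub-exponential norm $O(\sigma)$. The
variance form of Bernstein's inequality gives, for $x=O(\sqrt\ell)=o(\sqrt n)$,
\[
\Pr\bigl(\sqrt n\,|s_j-\beta_j|>\sigma x\bigr)
\le2\exp\{-(1-\epsilon/4-o(1))x^2/2\}.
\]
At $x=(1+\epsilon/2)\mu_*$ this is $o(R/p)$, because
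$(1-\epsilon/4)(1+\epsilon/2)^2>1$. At $x=\epsilon\mu_*/2$ it is $o(1)$. So only
$o_P(R)$ null features, and all but $o_P(R)$ signals, have
$\sqrt n|s_j|>(1+\epsilon/2)\sigma\mu_*$. Hence $T$ contains $R-o_P(R)$ signals.

On the third part these signals have size at least $\mu\sqrt{n_3/n}$, which is at
least a fixed multiple of $\sqrt\ell$. In \eqref{eq:power} we now have $m=R$, so
its first term is $O(\sqrt{\log\ell})$. Moreover,
\[
\frac{B_R^2}{R\ell}
=O\Bigl(\frac{k^2\ell}{nR}+\sqrt{\frac{k^4\ell}{n^2R}}\Bigr)\to0 .
\]
Thus \eqref{eq:power} holds with $\alpha\to0$ slowly, and the procedure is
powerful.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:lowdeg}}

\begin{proof}
(a) Let $T$ and $\beta^0$ be as in the proof of Theorem~\ref{Thm:limit}(c). Let
$u_j=\zeta_j/\sqrt R$ on $T$, with independent random signs $\zeta_j$, and $u_j=0$
elsewhere. Khintchine's inequality gives
$(\E|\ip{u}{u'}|^d)^{1/d}\le\sqrt{d/R}$. The assumption on $\mu$ lets us solve
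\eqref{eq:theta} with
\[
\theta^2\le\min\{\eta^2\sqrt{R/D},\ 1/4\},
\]
so Lemma~\ref{Lem:adv} gives $\Adv_D\to0$.

Given a valid procedure that is powerful under $P$, let $\alpha\to0$ slowly, and
consider the randomized test that rejects with probability
\[
\varphi=\frac{|\Sh\cap T|}{|\Sh|}\,\mathbf 1\{|\Sh\cap T|\ge(1-\alpha)R\}.
\]
Under $P$, $\varphi=1-\FDP$ with probability tending to one, so
$\E_P\varphi\ge1-q-o(1)$. Under $Q$, \eqref{eq:hidden} gives
$\beta_j=(1-\zeta_j)\mu/\sqrt n$ on $T$. With probability tending to one, at least
$(1/2-\alpha)R$ members of $T$ are therefore null, and then
$\FDP\ge(1/2-2\alpha)\varphi$. Hence $\E_Q\varphi\le2q+o(1)$.

(b) Take $\beta^0=0$, and let $u$ equal $R^{-1/2}$ on a uniformly random
$R$-subset of $F_1$ and zero elsewhere. Then $\ip{u}{u'}=J_1/R$ for a
hypergeometric $J_1$, and $\E e^{J_1}\le\exp(2R^2/|F_1|)\le2$ for large $p$. It
follows that $\E J_1^d\le2\,d!$, and so $(\E|\ip{u}{u'}|^d)^{1/d}\le2d/R$. The
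assumption on $\mu$ lets us solve \eqref{eq:theta} with
\[
\theta^2\le\min\{\eta^2R/(2D),\ 1/4\},
\]
and Lemma~\ref{Lem:adv} again gives $\Adv_D\to0$. By \eqref{eq:hidden}, each
component of $Q$ has $R$ coefficients of absolute value
$\mu/\sqrt n\ge\sigma\mu/\sqrt n$. Under $P$ every feature is null, so a valid
procedure has $P(\Sh\ne\emptyset)\le q+o(1)$. If it is powerful under $Q$, then
$Q(\Sh\ne\emptyset)\to1$. The required test is $\mathbf 1\{\Sh\ne\emptyset\}$.
\end{proof}

\end{document}
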